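# The beta function of a link

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Brylinski [**Br**] attached to a smooth knot $K\subset\mathbb R^3$ the integral $B_K(s)=\int_{K\times K}\|x-y\|^s\,dx\,dy$ and continued it to a meromorphic function of $s$. For a smooth link $L=K_1\cup\dots\cup K_m$ the same definition gives

$$B_L(s)=\sum_i B_{K_i}(s)+2\sum_{i<j}B_{K_i,K_j}(s),\qquad B_{K,K'}(s)=\int_{K\times K'}\|x-y\|^s\,dx\,dy. \tag{0-1}$$

The value $B_L(-2)$ is the Möbius energy of $L$, normalized to be $0$ for a round circle. The mixed term $E(K,K')=B_{K,K'}(-2)$ is the cross energy of Freedman, He and Wang [**F-H-W**].

Our subject is the geometry that appears when only one of the two integrations is carried out. For a closed curve $K$ in $S^n=\mathbb R^n\cup\{\infty\}$ put

$$V(x)=V_K(x)=\int_K\frac{dy}{\|x-y\|^2},\qquad g_K=\Bigl(\frac{V(x)}{\pi}\Bigr)^2\|dx\|^2. \tag{0-2}$$

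Then $g_K$ is a Möbius invariant Riemannian metric on $M_K=S^n\setminus K$. If $\ell$ denotes length in this metric, then

$$E(K,L)=\pi\,\ell(L). \tag{0-3}$$

**Theorem 0.1.** *Let $K$ be any closed rectifiable curve of positive length in $S^n$, $n\ge3$. Then $g_K$ is complete, its sectional curvatures satisfy $|\sec|\le1$, and its injectivity radius is at least $\pi$. In particular $M_K$ is a CAT(1) space. Unless $K$ is a round circle traversed once, both inequalities are strict at every point.*

These bounds do not depend on the shape or the knot type of $K$. We use them to obtain three sharp inequalities for the beta function. A link is *split* if some smooth sphere in its complement has components on both sides. A *Hopf tree* is a link obtained, up to isotopy, from an unknot by repeatedly adding a small meridian to one of the components.

**Theorem 0.2.** *Let $L$ be a non-split link with $m\ge2$ components.*

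*(1) We have*
$$B_L(-2)\ \ge\ \sum_i B_{K_i}(-2)+4\pi^2(m-1)\ \ge\ 4\pi^2(m-1).$$

*(2) The infimum of $B_L(-2)$ over the isotopy class of any Hopf tree is $4\pi^2(m-1)$. Every other non-split link has $B_L(-2)\ge 4\pi^2(m-1)+\delta$, where $\delta=16\pi-4\pi^2>10$.*

*(3) The value $4\pi^2(m-1)$ is attained only when $m=2$ and $L$ is a Möbius image of the standard Hopf link.*

**Theorem 0.3.** *Let $K$ be a knot and $L$ a link disjoint from it. If $K\cup L$ is non-split and $L$ is split, then $E(K,L)\ge4\pi^2$. The constant is sharp for the Borromean rings.*

**Theorem 0.4.** *Let $K\subset\mathbb R^3$ be a knot of Euclidean length $2\pi R$, and let $L$ be a non-empty link such that $K\cup L$ is a non-split link. For every real $s\le-2$,*
$$B_{K,L}(s)\ \ge\ 2\pi R^{s+2}\,\mathrm B\Bigl(-\frac{s+1}{2},\frac12\Bigr),$$
*where $\mathrm B$ is Euler's beta function. The constant is sharp for each such $s$. For $s>-2$ there is no positive lower bound.*

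Freedman, He and Wang conjectured that the standard Hopf link has the least energy among non-split links. For two components this was proved by Agol, Marques and Neves [**A-M-N**], using a reduction due to He [**He**] and the min-max theory developed for the Willmore conjecture. Their theorem follows from Theorem 0.1 in a few lines (Corollary 3.2), and we do not use it.

With three or more components, their theorem gives no information on links whose two-component sublinks are all split. Counting crossings as in [**F-H-W**] gives only $8\pi(m-1)$ in Theorem 0.2, and $8\pi$ for the Borromean rings in Theorem 0.3. Theorem 0.4 joins the theorem of [**A-M-N**], at $s=-2$, to the solution of Gehring's link problem [**E-S**], at $s=-\infty$.

The interpretation (0-3) of the cross energy as a length is known; see [**F-H-W**], [**He**], [**L-L**]. The function $V$ is a value of the pointwise beta function of [**F-V**]. To our knowledge the bounds of Theorem 0.1 are new. They are proved in sections 2 and 3. Theorems 0.2 and 0.3 are proved in section 4, and Theorem 0.4 in section 5.

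## 1. The case of a round circle

A Möbius transformation $T$ with scale factor $|T'|$ satisfies $\|Tx-Ty\|^2=|T'(x)|\,|T'(y)|\,\|x-y\|^2$. Hence

$$V_{TK}(Tx)\,|T'(x)|=V_K(x),$$

so $T$ is an isometry from $M_K$ to $M_{TK}$. This also shows that $g_K$ extends smoothly over $\infty$ when $\infty\notin K$.

A round circle can be moved to the $x_1$-axis. If $r$ is the distance to that axis, then $V=\pi/r$, and

$$g_K=\frac{dx_1^2+dr^2}{r^2}+g_{S^{n-2}}.$$

So $M_K$ is the product $\mathbb H^2\times S^{n-2}$ of the hyperbolic plane and the unit sphere. It is complete, has $|\sec|\le1$, and has injectivity radius exactly $\pi$.

Now take $n=3$. The circle $K$ together with any fibre $\{q\}\times S^1$ is a Möbius image of the standard Hopf link, and has $E=2\pi^2$. Three further examples show that our constants cannot be improved.

*Hopf trees.* Given a link made of round circles, add to one component $K$ a fibre of $M_K$ which is very close to a point of $K$. The new round circle has cross energy $2\pi^2$ with $K$, and arbitrarily small cross energy with the other components. By induction, every Hopf tree has representatives with $B_L(-2)$ arbitrarily close to $4\pi^2(m-1)$.

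*Borromean rings.* These consist of $K$ and the Bing double $L$ of a fibre. The two components of $L$ are clasped to each other at both ends. Each can be made to run half-way along the fibre and back, in an arbitrarily thin neighbourhood of it. Then $\ell(L)\to4\pi$, so $E(K,L)\to4\pi^2$.

*A circle and its axis.* If $K$ has radius $R$ and $L$ is its axis, then for $s\le-2$

$$B_{K,L}(s)=2\pi R\int_{-\infty}^{\infty}(R^2+h^2)^{s/2}\,dh=2\pi R^{s+2}\,\mathrm B\Bigl(-\frac{s+1}2,\frac12\Bigr). \tag{1-1}$$

By dominated convergence, this is the limit of $B_{K,L}(s)$ over large circles $L$ tangent to the axis at the centre of $K$. For $s>-2$, on the other hand, $B_{K,L}(s)\to0$ when $L$ is a shrinking meridian.

## 2. The curvature of the complement

Let $K\subset\mathbb R^n$ be a closed rectifiable curve of Euclidean length $l>0$. Integrals over $K$ are counted with multiplicity.

If $x$ is at distance $r\le l/2$ from $K$, then measuring arc length from a nearest point gives

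$$V(x)\ge2\int_0^r\frac{dt}{(r+t)^2}=\frac1r.$$

So a path which approaches $K$ has infinite length, and $g_K$ is complete.

Fix $x\in\mathbb R^n\setminus K$, and let $K^x$ be the image of $K$ under the inversion

$$y\mapsto w=\frac{y-x}{\|y-x\|^2}.$$

The element of arc length on $K^x$ is $\|x-y\|^{-2}dy$. Thus *$V(x)$ is the length of the closed curve $K^x$.* Write $\langle\cdot\rangle$ for the mean over $K^x$ with respect to arc length. In any orthonormal basis $e_1,\dots,e_n$ put

$$b=\langle w\rangle,\qquad v_i=\langle(w_i-b_i)^2\rangle,\qquad v=v_1+\dots+v_n.$$

Wirtinger's inequality, applied to the arc-length parameterization of $K^x$, gives

$$v\le\frac{V^2}{4\pi^2}. \tag{2-1}$$

Equality holds only if $K^x$, and hence $K$, is a round circle traversed once. (See [**A-C-F-G-H**] for an earlier use of inequalities of this type for knot energies.)

Differentiating with respect to $x$, we find

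$$\partial_i\|x-y\|^{-2}=2w_i\,\|x-y\|^{-2},\qquad \partial_i^2\|x-y\|^{-2}=\bigl(8w_i^2-2\|w\|^2\bigr)\|x-y\|^{-2}.$$

For $\phi=\log(V/\pi)$ it follows that

$$\phi_i=2b_i,\qquad \phi_{ii}=8v_i+4b_i^2-2v-2\|b\|^2. \tag{2-2}$$

The sectional curvature of the metric $e^{2\phi}\|dx\|^2$ on the plane of $e_1,e_2$ is

$$-e^{-2\phi}\bigl(\phi_{11}+\phi_{22}-\phi_1^2-\phi_2^2+\|\nabla\phi\|^2\bigr).$$

When (2-2) is substituted, all the terms containing $b$ cancel. Since $0\le v_1+v_2\le v$, the inequality (2-1) gives

**Proposition 2.1.** *The sectional curvature of $g_K$ at $x$ on the plane of $e_1,e_2$ is*
$$\frac{4\pi^2}{V^2}\,(v-2v_1-2v_2).$$
*Its absolute value is at most $1$. It is less than $1$ unless $K$ is a round circle traversed once.*

By Möbius invariance the same bounds hold at $\infty$.

## 3. The injectivity radius

A curvature bound does not by itself exclude short geodesic loops. We exclude them by using Proposition 2.1 in one more dimension. The lifting argument below is Klingenberg's (see [**C-E**]). The fact that moving a curve off the hyperplane lowers the cross energy is also used in [**A-M-N**].

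**Proposition 3.1.** *Suppose that $K$ is not a round circle traversed once. For every $p\in M_K$, the map $\exp_p$ is an embedding on some ball of radius greater than $\pi$.*

**Proof.** Regard $K$ as a curve in $S^{n+1}\supset S^n$, and give $M'=S^{n+1}\setminus K$ the metric (0-2). Reflection in $S^n$ is an isometry of $M'$ with fixed set $M_K$, so $M_K$ is totally geodesic in $M'$.

By section 2, $M'$ is complete and has $\sec<1$. By Rauch's comparison theorem, a geodesic segment of length at most $\pi$ has no conjugate points. Hence the map

$$F:TM'\to M'\times M',\qquad F(\xi)=(q,\exp_q\xi)\quad\text{for }\xi\in T_qM',$$

is a local diffeomorphism at every $\xi$ with $|\xi|\le\pi$.

Let $c:[0,1]\to M'$ be a smooth path of length at most $\pi$ starting at $q$. We lift it to $T_qM'$ by solving

$$\tilde c\,'=(d\exp_q)_{\tilde c}^{-1}\,c',\qquad \tilde c(0)=0.$$

By the Gauss lemma, $|\tilde c(t)|$ is at most the length of $c|_{[0,t]}$. So the solution stays in the closed ball of radius $\pi$ and exists on all of $[0,1]$. It depends continuously on parameters when $c$ varies in a smooth family.

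Now let $\xi_0,\xi_1\in T_pM_K$ have norm at most $\pi$, and suppose that $\exp_p\xi_0=\exp_p\xi_1$. Put $c_i(t)=\exp_p(t\xi_i)$. After a Möbius transformation we may assume that $K$, $c_0$ and $c_1$ lie in $\mathbb R^n$. For $\tau\ge0$ consider the translated paths

$$c_i^\tau=c_i+\tau e_{n+1}.$$

For $x\in\mathbb R^n\setminus K$ and $\tau>0$ we have

$$V(x+\tau e_{n+1})=\int_K\frac{dy}{\|x-y\|^2+\tau^2}\le\min\Bigl(V(x),\frac{l}{\tau^2}\Bigr).$$

So $c_i^\tau$ has length at most $\pi$, and this length tends to $0$ as $\tau\to\infty$.

Let $\xi_i(\tau)\in TM'$ be the endpoint of the lift of $c_i^\tau$. It is continuous in $\tau$, and $\xi_i(0)=\xi_i$. The two paths have the same endpoints, so $F(\xi_0(\tau))=F(\xi_1(\tau))$. Since $F$ is locally injective at these vectors, the set

$$I=\{\tau\ge0:\ \xi_0(\tau)=\xi_1(\tau)\}$$

is both open and closed in $[0,\infty)$.

As $\tau\to\infty$, both $\xi_0(\tau)$ and $\xi_1(\tau)$ converge to the zero vector at the point $\infty\in M'$. Near that vector $F$ is injective, so $I$ contains all large $\tau$. Therefore $0\in I$, that is, $\xi_0=\xi_1$.

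Thus $\exp_p$ is injective and non-singular on the closed ball of radius $\pi$ in $T_pM_K$. By compactness the same holds on a slightly larger ball. ∎

A complete connected Riemannian manifold with $\sec\le1$, in which any two points at distance less than $\pi$ are joined by a unique minimizing geodesic, is CAT(1) [**B-H**, Chapters II.1 and II.4]. Together with sections 1 and 2, this proves Theorem 0.1.

From now on we write $D(p,r)$ and $S(p,r)$ for the closed metric balls and the metric spheres of $M_K$. For $0<r<\pi$, the set $D(p,r)$ is a smoothly embedded ball disjoint from $K$, with boundary $S(p,r)$.

**Corollary 3.2** (Agol, Marques and Neves). *A non-split link $K\cup K'$ with two components has $E(K,K')\ge2\pi^2$. Equality holds only for Möbius images of the standard Hopf link.*

**Proof.** For $p\in K'$ we have $K'\subset D(p,\ell(K')/2)$. Suppose that $\ell(K')<2\pi$, or that $\ell(K')=2\pi$ and $K$ is not round. Then a slightly larger ball is embedded, and its boundary splits the link.

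There remains the case where $K$ is round and $\ell(K')=2\pi$. Since the link is non-split, $K'$ meets every spanning disc $\mathbb H^2\times\{\theta\}$, so it projects onto $S^1$. A projection of degree zero would then have length at least $4\pi$. So the degree is non-zero, and $\ell(K')=2\pi$ forces $K'$ to be a fibre. ∎

By (0-3), the critical points of $E(K,\cdot)$ among smooth regular closed curves are the closed geodesics of $M_K$. The length of a closed geodesic is at least twice the injectivity radius at any of its points. In $\mathbb H^2\times S^{n-2}$ the closed geodesics cover great circles of the second factor. This gives a statement with no topological hypothesis, which may be compared with the study of non-split critical links in [**L-L**].

**Corollary 3.3.** *In any dimension $n\ge3$, a critical point $(K,K')$ of the cross energy has $E(K,K')\ge2\pi^2$. Equality holds only for Möbius images of the standard Hopf link.*

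## 4. The energy of a non-split link

In the rest of the paper $n=3$ and all links are smooth. The words split and non-split always refer to links in $S^3$. A knot is non-split.

If two non-split sublinks of a link have a component in common, their union is non-split. So the maximal non-split sublinks partition the link. We call them its *pieces*.

Let $L$ be a link in $M_K$, and let $p\in M_K$. By Sard's theorem, $S(p,r)$ is transverse to $L$ for almost every $r\in(0,\pi)$. It then meets each component in an even number of points. Let $N(r)$ be the total number of these points. Since $d(p,\cdot)$ is 1-Lipschitz, every Borel function $f\ge0$ satisfies

$$\int_0^\pi f(r)N(r)\,dr\le\int_L f(d(p,y))\,d\ell(y). \tag{4-1}$$

**Lemma 4.1.** *Let $Q\subset M_K$ be a non-split link with $\ell(Q)<4\pi$, each of whose components has length less than $2\pi$. Then $Q$ lies in a closed ball of radius $\ell(Q)/4$.*

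**Proof.** We first treat a single component $C$, of length $\lambda<2\pi$, by the argument that Horn [**Ho**] used on the round sphere. Choose points $a,a'$ which bisect $C$. Put $\rho=d(a,a')\le\lambda/2$, and let $p$ be the midpoint of the minimizing geodesic from $a$ to $a'$.

For $x\in C$ put $\alpha=d(x,a)$ and $\alpha'=d(x,a')$. Then $\alpha+\alpha'\le\lambda/2$ and $|\alpha-\alpha'|\le\rho$. The triangle $xaa'$ has perimeter less than $2\pi$. The CAT(1) inequality and the formula for a median of a spherical triangle give

$$\cos d(x,p)\ge\frac{\cos\alpha+\cos\alpha'}{2\cos(\rho/2)}=\frac{\cos\frac{\alpha+\alpha'}2\,\cos\frac{\alpha-\alpha'}2}{\cos(\rho/2)}\ge\cos\frac\lambda4.$$

So $C\subset D(p,\lambda/4)$.

Choose such a ball for each component of $Q$. If two closed balls of radii $r_1,r_2$ meet, both lie in a ball of radius $r_1+r_2$, centred on a minimizing geodesic between their centres. Replace them by that ball, and repeat. We end with disjoint closed balls which cover $Q$, each containing at least one component. Their radii add up to $\ell(Q)/4<\pi$. If there were more than one ball, the boundary of a slight enlargement of one of them would split $Q$. ∎

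We also need a standard fact about connected sums, whose proof we include.

**Lemma 4.2.** *Let $J$ be a non-split link. Let $D$ be a smooth ball whose boundary $S$ meets $J$ transversally in exactly two points, lying on a component $C$. Let $P$ be the union of the components contained in $D$. Then $P\cup C$ is non-split.*

**Proof.** Suppose not. Among the spheres which split $P\cup C$ and are transverse to $S$, choose $\Sigma$ so that $\Sigma\cap S$ has the fewest circles.

Each of these circles bounds a disc in $\Sigma$, so it has linking number zero with $C$. It therefore does not separate the two points of $S\cap C$ on $S$, and it bounds a disc in $S\setminus C$. Surgery on $\Sigma$ along an innermost such disc gives two spheres disjoint from $P\cup C$, each meeting $S$ in fewer circles. Their sum is homologous to $\Sigma$ in the complement of $P\cup C$, so one of them still splits $P\cup C$. By minimality, $\Sigma\cap S$ is empty.

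Let $\Delta$ be the closed side of $\Sigma$ which does not contain the connected set $S\cup C$. It contains a component of $P$ and misses $S$, so it lies inside $D$. Since $J\cap D\subset P\cup C$, the sphere $\Sigma$ is disjoint from $J$ and splits it. This is a contradiction. ∎

**Proposition 4.3.** *Let $K$ be a knot and $L$ a non-empty link such that $K\cup L$ is a non-split link. If $E(K,L)<4\pi^2$, then $L$ is non-split, and it has a component $K'$ with $E(K,K')\ge2\pi^2$.*

**Proof.** We have $\ell(L)<4\pi$. It is enough to show that every piece of $L$ has a component of length at least $2\pi$, since there can then be only one piece.

Suppose that a piece $Q$ has no such component. By Lemma 4.1, $Q\subset D(p,a)$ for some $p$, where $a=\ell(Q)/4<\pi$. Apply (4-1) to the indicator function of $(a,\pi)$. This gives

$$\int_a^\pi N(r)\,dr\le\ell(L)-\ell(Q)<4(\pi-a).$$

So for some $r\in(a,\pi)$ the sphere $S(p,r)$ is transverse to $L$ and $N(r)<4$.

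We cannot have $N(r)=0$, because the sphere would then split $K\cup L$, with $Q$ inside and $K$ outside. Hence $N(r)=2$, and the two points lie on one component $C$, which is not in $Q$.

Apply Lemma 4.2 to $J=K\cup L$ and $D=D(p,r)$. It gives a non-split sublink $P\cup C$ of $L$ which strictly contains $Q$. This contradicts the maximality of $Q$. ∎

Proposition 4.3 and the second example of section 1 prove Theorem 0.3. They also show that

$$E(K,L)\ge2\pi^2 \tag{4-2}$$

whenever $L$ is non-empty and $K\cup L$ is non-split.

For the self-energies we use the following known result. By [**Br**, Proposition 3.1], $B_K(-2)+4$ is the Möbius energy of [**F-H-W**]. It is proved in [**F-H-W**] that

$$B_K(-2)\ge2\pi\,c(K)\ge0, \tag{4-3}$$

where $c(K)$ is the crossing number of the knot type, and that $B_K(-2)=0$ only for round circles. In particular, a knot with $B_K(-2)<6\pi$ is trivial.

**Proof of Theorem 0.2.** Put

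$$X(L)=\sum_{i<j}E(K_i,K_j),\qquad d_i=E(K_i,L\setminus K_i),$$

so that $\sum_i d_i=2X(L)$.

(1) By (0-1) and (4-3) it suffices to show that $X(L)\ge2\pi^2(m-1)$. We use induction on $m$, the case $m=1$ being trivial. If every $d_i\ge4\pi^2$, then $X(L)\ge2\pi^2m$. Otherwise choose $i$ with $d_i<4\pi^2$. By Proposition 4.3 the link $L'=L\setminus K_i$ is non-split and $d_i\ge2\pi^2$. Hence

$$X(L)=X(L')+d_i\ge2\pi^2(m-2)+2\pi^2.$$

(2) The statement about the infimum follows from (1) and section 1. Suppose now that $B_L(-2)<4\pi^2(m-1)+\delta$. We show by induction that $L$ is a Hopf tree. For $m=1$ this follows from (4-3), since $\delta<6\pi$.

Let $m\ge2$. Since $\delta<4\pi^2$, we have $X(L)<2\pi^2m$. So some $d_i<4\pi^2$, and $L'=L\setminus K_i$ is non-split. In the identity

$$B_L(-2)-4\pi^2(m-1)=\bigl[B_{L'}(-2)-4\pi^2(m-2)\bigr]+B_{K_i}(-2)+\bigl[2d_i-4\pi^2\bigr] \tag{4-4}$$

the three terms on the right are non-negative, so each is less than $\delta$. Thus $L'$ is a Hopf tree, $K_i$ is unknotted, and $d_i<8\pi$.

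We finish by counting crossings, as in [**F-H-W**] and [**He**]. The Gauss map $(x,y)\mapsto(x-y)/\|x-y\|$ from $K_i\times L'$ to $S^2$ has Jacobian at most $\|x-y\|^{-2}$. So the mean number of preimages of a point is at most $d_i/4\pi<2$. Hence there is a regular projection in which $K_i$ passes over $L'$ at most once. Since $L$ is non-split, it does so exactly once.

Push $K_i$ down below a horizontal plane lying under $L'$, except for a thin vertical finger at this crossing. This exhibits $K_i$ as a meridian of a component of $L'$ with a local knot tied in it. The local knot is trivial because $K_i$ is unknotted. So $L$ is a Hopf tree.

(3) If $B_L(-2)=4\pi^2(m-1)$, then (4-4) gives $d_i=2\pi^2$. By Proposition 4.3 a single component of $L'$ already contributes $2\pi^2$ to $d_i$. Any further component would contribute a positive amount, so $m=2$. Now Corollary 3.2 applies. ∎

A Brunnian link is a non-trivial link all of whose proper sublinks are trivial. Such a link is non-split, and if $m\ge3$ then Theorem 0.3 applies to each of its components. Summing over the components gives

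**Corollary 4.4.** *A Brunnian link with $m\ge3$ components has $B_L(-2)\ge4\pi^2m$.*

## 5. A Gehring type inequality

For $s\ne-2$ the beta function is not Möbius invariant, and the point $\infty\in M_K$ plays a special role. Let $K\subset\mathbb R^3$ have length $l=2\pi R$, and put

$$u=\frac{l\,V}{4\pi^2}.$$

We compare $u$ with the distance to $\infty$, using the notation of section 2. Inverting $K^x$ back to $K$ and applying Jensen's inequality, we get

$$l=V\,\langle\|w\|^{-2}\rangle\ge\frac{V}{v+\|b\|^2}.$$

With (2-1) this gives $\|b\|^2\ge V/l-V^2/4\pi^2$. By (2-2) the Euclidean gradient of $u$ is $2ub$. So the gradient in the metric $g_K$ satisfies

$$|\nabla u|^2=\frac{4\pi^2}{V^2}\,u^2\|b\|^2\ge u(1-u).$$

Hence $\psi=2\arcsin\sqrt u$ has $|\nabla\psi|\ge1$ on the region $0<u<1$.

Starting from a point $x$ of this region, follow the vector field $-\nabla\psi/|\nabla\psi|^2$. The sets $\{\epsilon\le u\le u(x)\}$ are compact in $\mathbb R^3\setminus K$. So the trajectory continues until $u\to0$, which means that it tends to $\infty$. Its length is at most $\psi(x)$, and therefore $d(x,\infty)\le\psi(x)<\pi$. This proves the next statement where $u<1$; where $u\ge1$ it is trivial.

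**Proposition 5.1.** *For every $x\in\mathbb R^3\setminus K$,*
$$u(x)\ge\sin^2\Bigl(\tfrac12\min\bigl(d(x,\infty),\pi\bigr)\Bigr).$$

**Proof of Theorem 0.4.** Put $\sigma=-s/2\ge1$. By Hölder's inequality,

$$\int_K\|x-y\|^s\,dx\ge l\,\Bigl(\frac{V(y)}{l}\Bigr)^{\sigma}.$$

On $L$ we have $dy=\pi\,d\ell/V$. Also $V/l=u/R^2$. So Proposition 5.1 gives

$$B_{K,L}(s)\ge\pi R^{s+2}\int_L f(d(y,\infty))\,d\ell(y),\qquad f(r)=\sin^{2\sigma-2}\bigl(\tfrac12\min(r,\pi)\bigr). \tag{5-1}$$

The function $f$ is non-decreasing. Let $a$ be the smaller of $\pi$ and $d(L,\infty)$. For $a<r<\pi$, the sphere $S(\infty,r)$ has a point of $L$ on one side and $K$ on the other. Since $K\cup L$ is non-split, this sphere meets $L$. So $N(r)\ge2$ for almost every such $r$.

Apply (4-1) to $\max(f-f(a),0)$, and recall from (4-2) that $\ell(L)\ge2\pi$. We obtain

$$\int_L f(d(y,\infty))\,d\ell\ \ge\ 2\int_a^\pi\bigl(f(r)-f(a)\bigr)\,dr+2\pi f(a)\ \ge\ 2\int_0^\pi f(r)\,dr=2\,\mathrm B\bigl(\sigma-\tfrac12,\tfrac12\bigr).$$

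With (5-1) this is the required inequality. Its sharpness, and the statement for $s>-2$, were shown in section 1. ∎

Raise both sides of Theorem 0.4 to the power $1/s$ and let $s\to-\infty$. We find that the Euclidean distance from $K$ to $L$ is at most $R$. In other words, a knot which stays at distance at least $1$ from the rest of a non-split link has length at least $2\pi$. For two components this is Gehring's link inequality [**E-S**].

We do not know whether $E(K,K')\ge2\pi^2\,|\mathrm{lk}(K,K')|$ always holds. Section 1 shows that it does when $K$ is round, but Theorem 0.1 does not seem to imply it in general.

## REFERENCES

[**A-C-F-G-H**] A. Abrams, J. Cantarella, J. H. G. Fu, M. Ghomi and R. Howard, *Circles minimize most knot energies*, Topology **42** (2003), 381–394

[**A-M-N**] I. Agol, F. C. Marques and A. Neves, *Min-max theory and the energy of links*, J. Amer. Math. Soc. **29** (2016), 561–578

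[**B-H**] M. R. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Grundlehren vol. **319**, Springer (1999)

[**Br**] J.-L. Brylinski, *The beta function of a knot*, Internat. J. Math. **10** (1999), 415–423

[**C-E**] J. Cheeger and D. G. Ebin, *Comparison Theorems in Riemannian Geometry*, North-Holland (1975)

[**E-S**] M. Edelstein and B. Schwarz, *On the length of linked curves*, Israel J. Math. **23** (1976), 94–95

[**F-H-W**] M. H. Freedman, Z.-X. He and Z. Wang, *Möbius energy of knots and unknots*, Ann. of Math. **139** (1994), 1–50

[**F-V**] E. J. Fuller and M. K. Vemuri, *The Brylinski beta function of a surface*, arXiv:1012.4096

[**He**] Z.-X. He, *On the minimizers of the Möbius cross energy of links*, Experiment. Math. **11** (2002), 244–248

[**Ho**] R. A. Horn, *On Fenchel's theorem*, Amer. Math. Monthly **78** (1971), 380–381

[**L-L**] C. Li and R. Li, *A gap theorem for the Möbius cross energy near the Hopf link*, arXiv:2609.12102
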